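\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\et}{\quad\mbox{and}\quad}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\uy}{\mathbf{y}}
\newcommand{\uz}{\mathbf{z}}
\newcommand{\hw}{\widehat{w}}
\newcommand{\hl}{\widehat{\lambda}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\begin{document}

\baselineskip=17pt

\title{Uniform $p$-adic approximation in arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The subject of this paper is the question whether the box principle
gives the best exponents of uniform approximation to the successive
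powers of a $p$-adic number. Fix a prime $p$, and normalize the
absolute value of $\bQ_p$ by $|p|_p=1/p$. The simplest instance of the
question concerns an irrational number $\xi\in\bZ_p$. For each
$Y\ge1$, there are integers $x_0,x_1$, not both zero, with
\[
 \max\{|x_0|,|x_1|\}\le Y \et |x_0\xi-x_1|_p\le pY^{-2},
\]
and it is classical that there is no irrational $\xi$ for which the
exponent $2$ can be increased for all large $Y$.

For an integer $n\ge1$, let $\bZ[T]_{\le n}$ be the group of integer
polynomials of degree at most $n$. Write $\|\ux\|$ for the Euclidean
norm of a point $\ux$, and $\|F\|$ for that of the vector of
coefficients of a polynomial $F$. For a transcendental number
$\xi\in\bQ_p$, the above estimate has two extensions to degree $n$.
We denote by $\hw_n(\xi)$ the supremum of all $w$ such that
\[
 \|F\|\le Y, \quad |F(\xi)|_p\le Y^{-w-1}
\]
has a non-zero solution $F\in\bZ[T]_{\le n}$ for every sufficiently
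large $Y$. We denote by $\hl_n(\xi)$ the supremum of all $\lambda$
such that
\[
 \|\ux\|\le Y, \quad
 \max_{1\le j\le n}|x_0\xi^j-x_j|_p\le Y^{-\lambda-1}
\]
has a non-zero solution $\ux=(x_0,\dots,x_n)\in\bZ^{n+1}$ for every
sufficiently large $Y$. The box principle gives
\begin{equation}
 \label{box}
 \hw_n(\xi)\ge n \et \hl_n(\xi)\ge 1/n,
\end{equation}
and it follows from the work of Sprind\v{z}uk \cite{Sp} that equality
holds for almost all $\xi$. The problem is to decide whether equality
holds for \emph{every} transcendental $\xi$.

The study of such exponents began, for real numbers, with the work of
Davenport and Schmidt \cite{DS} on approximation by algebraic
integers. In degree two, Roy \cite{Ro} showed that their upper bound
is attained, so that the box principle is not optimal. Teuli\'e
\cite{Te} carried the method of \cite{DS} over to $\bQ_p$. Zelo
\cite{Ze}, and later Bugeaud \cite{Bu} with a simpler construction,
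proved that his bound in degree two cannot be lowered. Together,
these results read as follows.

\begin{theorem}[Teuli\'e, Zelo, Bugeaud]
The supremum of $\hl_2(\xi)$ over the transcendental numbers
$\xi\in\bQ_p$ is $(\sqrt5-1)/2$.
\end{theorem}

For $n\ge3$, the results in the literature are upper bounds. Besides
those of \cite{Te}, we mention the estimate
$\hl_n(\xi)\le\lceil n/2\rceil^{-1}$ of Badziahin, Bugeaud and
Schleischitz \cite{BBS}, which is the analog of a theorem of Laurent.
To our knowledge, no transcendental $p$-adic number was known for
which an inequality in (\ref{box}) is strict with some $n\ge3$. (The
same question is raised for real numbers in \cite{Sc} and \cite{Po};
we do not treat it here.) Our main result shows that such numbers
exist for each prime and in each degree.

\begin{theorem}
 \label{main}
For each integer $n\ge2$, there exists $\delta>0$ with the following
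property. For any prime $p$, the transcendental numbers
$\xi\in\bZ_p$ with
\[
 \hw_n(\xi)\ge n+\delta \et \hl_n(\xi)\ge\frac1n+\delta
\]
form a set of Hausdorff dimension at least $\delta$.
\end{theorem}

The assertion on the dimension appears to be new also for $n=2$. Our
value of $\delta$ is small and we make no attempt to optimize it.

To approximate $\xi$ by algebraic integers of degree $n+1$, the method
of \cite{DS,Te} starts from $n+1$ linearly independent polynomials of
$\bZ[T]_{\le n}$ which are small at $\xi$. The next statement shows
that this method cannot reach the natural exponent $n+1$ for any
$n\ge2$. It leaves open the value of the optimal exponent in that
problem.

\begin{corollary}
 \label{cor}
Let $n\ge2$. There exist a transcendental number $\xi\in\bZ_p$ and a
real number $\tau<n+1$ such that, for each sufficiently large $Y$, the
polynomials $F\in\bZ[T]_{\le n}$ with $\|F\|\le Y$ and
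$|F(\xi)|_p\le Y^{-\tau}$ span a space of dimension at most $n$.
\end{corollary}

The construction also shows that the values $n$ and $1/n$ are not
isolated. In particular, $\hw_n$ and $\hl_n$ take infinitely many
values at transcendental numbers.

\begin{theorem}
 \label{close}
Let $n\ge2$ and $\kappa>0$. The transcendental numbers $\xi\in\bZ_p$
with
\[
 n<\hw_n(\xi)<n+\kappa \et \frac1n<\hl_n(\xi)<\frac1n+\kappa
\]
form a set of positive Hausdorff dimension.
\end{theorem}

As in Khintchine's construction of singular points \cite{Kh}, we
follow a sequence of rational hyperplanes. His argument passes from
one hyperplane to the next through their intersection. It extends to
manifolds of dimension at least two \cite{KMW}, but not to curves (see
\S4 of \cite{KMWW}). Here the hyperplanes are irreducible polynomials
of degree $n$, and $\xi$ is a limit of roots of these polynomials.

In Section 2, we express the problem in terms of two families of
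lattices indexed by the powers of $p$. Each polynomial provides short
vectors over a long range of indices, and the difficulty is to cover
the gap between two consecutive ranges. Section 3 collects the
estimates which follow from Liouville's inequality. In Section 4, we
show that a polynomial whose derivative is small at its root yields an
integer point covering the beginning of the gap. In Section 5, we
cover the rest of the gap with a second point, and use that point to
produce a new polynomial with small derivative. The proofs are
completed in Section 6.

\section{Two dual families of lattices}

From now on, $n\ge2$ and $p$ are fixed, and the constants implied by
$\ll$ and $\gg$ depend only on them. A \emph{level} is a number $p^k$
with $k\in\bZ$ and $k\ge0$. Congruences modulo a level are taken in
$\bZ_p$.

For a lattice $L$ of rank $k\le n+1$ in a Euclidean space, we denote
by $\det L$ its covolume, by $\mu_1(L)\le\dots\le\mu_k(L)$ its
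successive minima, and by $L^*$ its dual in the real span of $L$. We
use the theorems of Minkowski and Mahler in the form
\[
 \det L\ll\mu_1(L)\cdots\mu_k(L)\ll\det L \et \mu_1(L)\mu_k(L^*)\ll1 .
\]
We also use the fact that $L$ has a basis of vectors of norm
$\ll\mu_k(L)$, so that each point of its real span is at distance
$\ll\mu_k(L)$ from $L$ (see Chapters V and VIII of \cite{Ca}).

For $\ux=(x_0,\dots,x_n)$ and $F=a_0+\dots+a_nT^n$, put
$\scal{\ux}{F}=a_0x_0+\dots+a_nx_n$. For $\xi\in\bZ_p$ and a level
$q$, consider the usual congruence lattices (compare with \S3 of
\cite{Di})
\begin{align*}
 \Lambda(\xi,q)&=\{F\in\bZ[T]_{\le n}\,;\ F(\xi)\equiv0 \bmod q\},\\
 M(\xi,q)&=\{\ux\in\bZ^{n+1}\,;\ x_j\equiv x_0\xi^j \bmod q
            \ \mbox{ for } 1\le j\le n\}.
\end{align*}
They depend only on $\xi$ modulo $q$ and have covolumes $q$ and $q^n$.
A point $\ux\in\bZ^{n+1}$ belongs to $M(\xi,q)$ if and only if
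\begin{equation}
 \label{pairing}
 \scal{\ux}{F}\equiv x_0F(\xi) \bmod q
 \quad\mbox{for all } F\in\bZ_p[T]_{\le n}.
\end{equation}
Thus $M(\xi,q)\subseteq q\Lambda(\xi,q)^*$, with equality because the
covolumes agree. We always write $X=q^{1/(n+1)}$, and we define
\[
 \Delta(\xi,q)=X^{-1}\mu_1(\Lambda(\xi,q)) \et
 \Delta^*(\xi,q)=X^{-n}\mu_1(M(\xi,q)).
\]
These are the first minima of two dual lattices of covolume $1$. In
either lattice, the points orthogonal to a shortest vector of the
other form a lattice of rank $n$, whose covolume is the norm of that
vector. So Minkowski's theorem gives
\begin{equation}
 \label{transfer}
 \Delta(\xi,q)\ll\Delta^*(\xi,q)^{1/n} \et
 \Delta^*(\xi,q)\ll\Delta(\xi,q)^{1/n}.
\end{equation}

\begin{lemma}
 \label{exponents}
For any transcendental $\xi\in\bZ_p$, we have
\begin{align*}
 \frac1{\hw_n(\xi)+1}
   &=\frac1{n+1}+\limsup_{q\to\infty}\frac{\log\Delta(\xi,q)}{\log q},\\
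 \frac1{\hl_n(\xi)+1}
   &=\frac n{n+1}+\limsup_{q\to\infty}\frac{\log\Delta^*(\xi,q)}{\log q}.
\end{align*}
\end{lemma}

\begin{proof}
The right hand side of the first formula is the upper limit $a$ of
$\log\mu_1(\Lambda(\xi,q))/\log q$. Let $a'>a$. For large $Y$, take
the largest level $q$ with $q^{a'}\le Y$. Then $\Lambda(\xi,q)$
contains some $F\ne0$ with $\|F\|\le Y$, and
$|F(\xi)|_p\le pY^{-1/a'}$. Hence $\hw_n(\xi)+1\ge1/a'$. Conversely,
if $0<w<\hw_n(\xi)$, the choice $Y=q^{1/(w+1)}$ shows that
$\mu_1(\Lambda(\xi,q))\le q^{1/(w+1)}$ for large $q$, and so
$a\le1/(w+1)$. The second formula is proved in the same way.
\end{proof}

A vector found at one level can be used at the others. Let $r$ be a
level, and let $F\in\Lambda(\xi,r)$ and $\ux\in M(\xi,r)$ be non-zero.
Their products by $\max\{1,q/r\}$ belong to $\Lambda(\xi,q)$ and
$M(\xi,q)$ respectively. So, for each level $q$, we have
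\begin{equation}
 \label{ranges}
 \Delta(\xi,q)\le\|F\|\max\Big\{\frac1X,\frac{X^n}r\Big\} \et
 \Delta^*(\xi,q)\le\|\ux\|\max\Big\{\frac1{X^n},\frac Xr\Big\}.
\end{equation}

\section{Lattices attached to an algebraic number}

Let $P\in\bZ[T]$ be a primitive irreducible polynomial of degree $n$
with a root $\alpha\in\bZ_p$. We put
\[
 H=\|P\|, \quad D=|P'(\alpha)|_p^{-1}, \quad
 P=\sum_{j=1}^nc_j(T-\alpha)^j, \quad
 e_j(\ux)=\scal{\ux}{(T-\alpha)^j}.
\]
Then $|c_1|_p=1/D$ and, as $P$ is primitive, one of the $c_j$ is a
unit of $\bZ_p$. The linear forms $e_0,\dots,e_n$ are a system of
coordinates on $\bZ_p^{n+1}$, with $e_0(\ux)=x_0$. The lattice
$M(\alpha,q)$ is defined by $e_1\equiv\dots\equiv e_n\equiv0$ modulo
$q$.

The lattice $L=\{\ux\in\bZ^{n+1}\,;\ \scal{\ux}{P}=0\}$ has rank $n$
and covolume $H$. It is dense in the submodule $L_p$ of $\bZ_p^{n+1}$
defined by
\begin{equation}
 \label{relation}
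 c_1e_1+\dots+c_ne_n=0.
\end{equation}
This equation expresses one of $e_1,\dots,e_n$ as a $\bZ_p$-linear
combination of the other $n-1$. Therefore, for each level $q$, the
lattice
\[
 \Gamma(q)=L\cap M(\alpha,q)
\]
has index $q^{n-1}$ in $L$, and $\det\Gamma(q)=Hq^{n-1}$.

\begin{lemma}
 \label{liouville}
With the above notation, the following estimates hold.
\begin{itemize}
\item[(i)] If $F\in\bZ[T]_{\le n}$ is not a multiple of $P$, then
 $|F(\alpha)|_p\ge(H\|F\|)^{-n}$. In particular $D\ll H^{2n}$.
\item[(ii)] For each level $q\ge H^{2n}$, we have
 \[
  \mu_{n+1}(\Lambda(\alpha,q))\ll H^{n-2}q^{1/n} \et
  \mu_n(\Gamma(q))\ll Hq^{1-1/n}.
 \]
\item[(iii)] For each level $q$, we have
 $\mu_1(\Gamma(q))\gg H^{2-2n}q^{1-1/n}$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the resultant of $P$ and $F$, both viewed as polynomials of
degree $n$, is a non-zero integer. By Hadamard's inequality, its
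absolute value is at most $(H\|F\|)^n$. As it lies in the ideal
$(P,F)$ of $\bZ[T]$, its $p$-adic absolute value is at most
$|F(\alpha)|_p$. This gives the first assertion, and the choice
$F=P'$ gives the second.

Let $q\ge H^{2n}$. By (i), the elements of $\Lambda(\alpha,q)$ outside
$\bZ P$ have norm at least $q^{1/n}/H\ge H$. So the first minimum of
this lattice is $H$ and the others are at least $q^{1/n}/H$. Since
their product is $\ll q$, we get the first estimate of (ii).

Now project $\Lambda(\alpha,q)$ on the hyperplane orthogonal to $P$.
A non-zero point of the image has a preimage whose component along $P$
has norm at most $H/2$. Its own norm is therefore at least
$q^{1/n}/(2H)$. The dual of the image is the intersection of
$\Lambda(\alpha,q)^*$ with the hyperplane, namely $q^{-1}\Gamma(q)$.
Mahler's theorem then yields the second estimate of (ii).

For $q\ge H^{2n}$, we deduce that
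\[
 \mu_1(\Gamma(q))\gg\frac{Hq^{n-1}}{(Hq^{1-1/n})^{n-1}}
 =H^{2-n}q^{1-1/n},
\]
which implies (iii). For $q<H^{2n}$, the lower bound in (iii) is less
than $1$ and there is nothing to prove.
\end{proof}

The next lemma says that a point close to the tangent at $\alpha$ to
the curve $(1,T,\dots,T^n)$ is close to the curve itself.

\begin{lemma}
 \label{slide}
Let $q$ be a level, let $\ux\in\bZ^{n+1}$ and let $s\in\bZ_p$. Suppose
that, modulo $q$, we have $s^2\equiv0$, $e_1(\ux)\equiv x_0s$ and
$e_j(\ux)\equiv0$ for $2\le j\le n$. Then $\ux\in M(\alpha+s,q)$.
\end{lemma}

\begin{proof}
For $F=\sum_j f_j(T-\alpha)^j\in\bZ_p[T]_{\le n}$, we find
\[
 \scal{\ux}{F}=\sum_{j=0}^n f_je_j(\ux)\equiv x_0(f_0+f_1s)
 \equiv x_0F(\alpha+s) \bmod q,
\]
which is the condition (\ref{pairing}).
\end{proof}

\section{Polynomials with small derivative}

We keep the notation of Section 3. Suppose that $|P(\xi)|_p=1/u$. By
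(\ref{ranges}), the polynomial $P$ makes $\Delta(\xi,q)$ small as long
as $X$ lies well between $H$ and $(u/H)^{1/n}$. When $D$ is large, the
following proposition provides a point which makes $\Delta^*(\xi,q)$
small at the upper end of this range, for suitable $\xi$.

We find this point by applying Minkowski's theorem with a weaker
condition in the tangent direction, and then moving along the curve.
This device is borrowed from the study of rational points near curves
(see \cite{BDV}). Here it is applied inside the hyperplane $L$, and
the gain comes from the fact that this hyperplane is almost tangent to
the curve.

\begin{proposition}
 \label{bridge}
There is a constant $c>0$, depending only on $n$, with the following
property. Suppose that $D>1$ and that $H$ is large enough in terms of
$n$ and $p$. For any level $B\ge H^{2c}$, there exist levels $r$ and
$u$ with $H^{-c}B\le r\le u\le H^cB$, a number $\eta\in\bZ_p$ with
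$|\eta-\alpha|_p=D/u$, and a non-zero point $\uy\in M(\eta,r)$ with
\begin{equation}
 \label{normy}
 \|\uy\|\,(u/H)^{1/n}\ll D^{-1/n^2}r.
\end{equation}
\end{proposition}

\begin{proof}
We take $c=4n^2+1$. Since $D\ll H^{2n}$, we have $pD^2\le H^c$ for
large $H$. Consider the lattice
\[
 G=\{\ux\in L\,;\ e_j(\ux)\equiv0\bmod B \ \mbox{ for } 2\le j\le n\}.
\]
By (\ref{relation}), the form $e_1$ induces a homomorphism from $G$ to
the cyclic group $(B/D)\bZ_p/B\bZ_p$ of order $D$, with kernel
$\Gamma(B)$. This map is onto. Indeed, as $D>1$, there is an index
$j\ge2$ for which $c_j$ is a unit. Then $L_p$ contains the point with
$e_1=B/D$, with $e_j=-c_1B/(c_jD)\in B\bZ_p$ and with all other
coordinates zero, and $L$ is dense in $L_p$. Therefore
\[
 \det G=\rho^n \quad\mbox{where}\quad \rho=(HB^{n-1}/D)^{1/n}.
\]
We choose a non-zero point $\ux\in G$ as follows.

\smallskip
\noindent{\bf Case 1.} If $\mu_1(G)\le D^{-1/n^2}\rho$, we take $\ux$
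with $\|\ux\|\le D^{-1/n^2}\rho$.

\smallskip
\noindent{\bf Case 2.} Otherwise, we have
$\mu_n(G)\ll\rho^n/\mu_1(G)^{n-1}\le D^{(n-1)/n^2}\rho$. Any basis of
$G$ has an element which maps to a generator of the above cyclic
$p$-group. So we may take $\ux$ with
\[
 \|\ux\|\ll D^{(n-1)/n^2}\rho \et |e_1(\ux)|_p=D/B.
\]

In both cases, we have $\|\ux\|\ll(HB^{n-1})^{1/n}$. Write
$\ux=g\uy$, where $g$ is a level and $\uy\in L$ is not divisible by
$p$, and put $r=B/g$. If $r\ge D$, then $\uy\in\Gamma(r/D)$ and Lemma
\ref{liouville} (iii) gives
\[
 \|\uy\|\gg H^{2-2n}(r/D)^{1-1/n}.
\]
This holds trivially if $r<D$. Comparing with the upper bound for
$\|\ux\|$, we obtain
\[
 g\ll H^{1+2n(n-1)}D^{n-1}\ll H^{1+4n(n-1)}.
\]
Hence $g\le H^c$ and $r\ge H^{-c}B\ge H^c\ge pD^2$.

Now $e_1(\uy)$ is divisible by $r/D$, and $e_2(\uy),\dots,e_n(\uy)$
are divisible by $r$. As $\uy$ is not divisible by $p$, it follows
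that $y_0$ is a unit of $\bZ_p$. Define
\[
 s=\begin{cases}
    e_1(\uy)/y_0 &\mbox{if } e_1(\uy)\not\equiv0\bmod r,\\
    r &\mbox{otherwise,}
   \end{cases}
 \qquad \eta=\alpha+s, \qquad u=\frac D{|s|_p}.
\]
Then $r/D\le|s|_p^{-1}\le r$, and so $r\le u\le Dr\le H^cB$. In Case
2, we have $u=r$. Since $r\ge D^2$, we also have $s^2\equiv0$ modulo
$r$, and Lemma \ref{slide} shows that $\uy\in M(\eta,r)$. Finally,
\[
 \frac{\|\uy\|^nu}{Hr^n}=\frac{\|\ux\|^nu}{HB^n}
 =\Big(\frac{\|\ux\|}\rho\Big)^n\frac u{DB}.
\]
In Case 1, this is at most $D^{-1/n}$ because $u\le DB$. In Case 2, it
is $\ll D^{(n-1)/n}D^{-1}=D^{-1/n}$ because $u\le B$. This proves
(\ref{normy}).
\end{proof}

\section{Construction of the next polynomial}

Put $\epsilon=1/(5n^2)$ and let $\ell$ be the smallest odd prime
different from $p$. Let $C$ be a constant which is large in terms of
$n$ alone, and let $H_0$ be large in terms of $n$, $p$ and $C$.

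We say that $(P,\alpha)$ is an \emph{admissible pair} if
$P\in\bZ[T]_{\le n}$ is primitive, if its reduction modulo $\ell$ is
irreducible of degree $n$, if $\alpha\in\bZ_p$ is a root of $P$, and
if the numbers $H$ and $D$ of Section 3 satisfy
\[
 H\ge H_0 \et D\ge H^\epsilon.
\]
To such a pair, we attach the numbers $\beta$ and $S$ and the ball
$\cB$ given by
\[
 \beta=D^{1/(2n^2)}, \quad S=\beta H, \quad
 \cB=\{\xi\in\bZ_p\,;\ |\xi-\alpha|_p\le H^{-2n}\}.
\]
For a pair $(P_1,\alpha_1)$, the corresponding objects are denoted
$H_1$, $D_1$, $S_1$ and $\cB_1$.

The auxiliary prime $\ell$ serves only to ensure irreducibility, in
the spirit of Bugeaud and Teuli\'e \cite{BT}. Since $\bF_{\ell^n}$ has
more than $n$ elements of degree $n$ over $\bF_\ell$, there are at
least two monic irreducible polynomials of degree $n$ over
$\bF_\ell$.

We use Hensel's lemma in the following form. If $Q\in\bZ_p[T]$ and
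$\theta\in\bZ_p$ satisfy $|Q(\theta)|_p<|Q'(\theta)|_p^2$, then $Q$
has a root $\alpha_1\in\bZ_p$ with
$|\alpha_1-\theta|_p\le|Q(\theta)|_p/|Q'(\theta)|_p$ and
$|Q'(\alpha_1)|_p=|Q'(\theta)|_p$.

\begin{lemma}
 \label{start}
There exists an admissible pair.
\end{lemma}

\begin{proof}
Let $D$ be a large level. Choose $Q\in\bZ[T]_{\le n}$ of norm
$\ll D^3$ which is congruent to $T^2+DT$ modulo $D^3$ and is
irreducible of degree $n$ modulo $\ell$. By Hensel's lemma with
$\theta=0$, it has a root $\alpha\in\bZ_p$ with $|Q'(\alpha)|_p=1/D$.
The content of $Q$ is prime to $p\ell$. Its primitive part $P$
satisfies $D^{1/(2n)}\ll\|P\|\ll D^3$ by Lemma \ref{liouville} (i).
So $(P,\alpha)$ is admissible if $D$ is large enough.
\end{proof}

\begin{proposition}
 \label{step}
Put $\nu=\epsilon/(7Cn^2(n+1))$, and let $(P,\alpha)$ be an admissible
pair. There exist a level $u$ with $H^C\le u\le H^{3C}$ and a finite
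family of at least $u^{\epsilon/2}$ admissible pairs $(P_1,\alpha_1)$,
whose roots $\alpha_1$ are pairwise incongruent modulo $u^2$, such
that each of these pairs has the following properties:
\begin{itemize}
\item[(a)] we have $u^{1/n}\le H_1\le u$ and $\cB_1\subseteq\cB$;
\item[(b)] for each $\xi\in\cB_1$ and each level $q$ with
 $S\le q^{1/(n+1)}\le S_1$, we have
 \[
  \min\{\Delta(\xi,q),\Delta^*(\xi,q)\}\le q^{-\nu};
 \]
\item[(c)] for each $\xi\in\cB_1$, there is a level $q\ge u$ with
 $\Delta(\xi,q)\ge q^{-(2n+2)/C}$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Proposition \ref{bridge} with the smallest level $B\ge H^{2C}$.
It provides $r$, $u$, $\eta$ and $\uy$, with $H^C\le u\le H^{3C}$. Let
$t$ and $b$ be the smallest levels with $t\ge u^\epsilon$ and
$b\ge u^{1/n}$, and put
\[
 v=ubt^3.
\]
We have $D\ll H^{2n}$ and $t\ge H^{\epsilon C}$. So, by the choice of
$C$ and $H_0$, any of the fixed powers of $H$ and $D$ which occur
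below, multiplied by an implied constant, is smaller than
$t^{1/(100n)}$. Since $\epsilon\le1/20$, we have $t\ll u^{1/20}$ and
$v\ll u^{33/20}$. In particular,
\begin{equation}
 \label{sizes}
 D^2\le t, \quad Dt<u/D \et (Dt)^2<v\le(u/D)^2.
\end{equation}

\medskip
\noindent{\bf Step 1: a second point.}
The number $u/(c_1(\eta-\alpha))$ is a unit of $\bZ_p$. Choose
$\zeta\in\bZ_p$ congruent to it modulo $D$. Then $\zeta$ is a unit,
and there are $t/D\ge u^{\epsilon/2}$ choices for its class modulo
$t$. Each class will give one pair $(P_1,\alpha_1)$. Choose also
$R\in\bZ[T]_{\le n}$ whose reduction modulo $\ell$ is irreducible of
degree $n$ and is not proportional to that of $P$.

We claim that there is a point $\uz\in\bZ^{n+1}$ with
\begin{equation}
 \label{z1}
 \scal{\uz}{P}=u \et \|\uz\|\le 2u/H
\end{equation}
which satisfies the congruences
\begin{equation}
 \label{z2}
 \begin{gathered}
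  e_1(\uz)\equiv u/c_1 \bmod v, \qquad
  e_j(\uz)\equiv0\bmod v \quad(2\le j\le n),\\
  z_0\equiv\zeta\bmod t, \qquad \scal{\uz}{R}\equiv0\bmod\ell.
 \end{gathered}
\end{equation}
Since $P$ is primitive, the integer solutions of $\scal{\uz}{P}=u$
form a translate of $L$. They are dense in the product of the sets of
solutions over $\bZ_p$ and over $\bZ_\ell$. Over $\bZ_p$, there is the
solution with $(e_0,\dots,e_n)=(\zeta,u/c_1,0,\dots,0)$. Over
$\bZ_\ell$, there is a solution with $\scal{\uz}{R}=0$, because $P$
and $R$ are linearly independent modulo $\ell$. So some integer
solution satisfies (\ref{z2}).

We may add to this solution any point of $\ell t\,\Gamma(v)$. By Lemma
\ref{liouville} (ii), the last minimum of that lattice is
\[
 \ll tHv^{1-1/n}\ll Hu^{1-1/n^2}t^4\ll Hu^{1-\epsilon}.
\]
The real hyperplane $\scal{\uz}{P}=u$ contains a point of norm $u/H$.
We can thus choose $\uz$ at distance $\ll Hu^{1-\epsilon}$ from that
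point, hence at distance at most $u/H$. This proves the claim.

Put $\theta=\alpha+u/(c_1z_0)$, so that $|\theta-\alpha|_p=D/u$. By
(\ref{sizes}), (\ref{z2}) and Lemma \ref{slide}, we have
\begin{equation}
 \label{z3}
 \uz\in M(\theta,v).
\end{equation}
Moreover, the choice of $\zeta$ gives
\begin{equation}
 \label{thetaeta}
 \theta-\eta
 =\frac{\eta-\alpha}{z_0}\Big(\frac u{c_1(\eta-\alpha)}-z_0\Big)
 \equiv0\bmod u.
\end{equation}
Distinct classes of $\zeta$ modulo $t$ lead to numbers $\theta$ which
are incongruent modulo $ut/D$.

\medskip
\noindent{\bf Step 2: the new pair.}
By the Chinese remainder theorem, there is a polynomial
$F=\sum_jf_j(T-\alpha)^j$ in $\bZ[T]_{\le n}$ with
\[
 f_0\equiv ut\bmod put, \quad f_1\equiv0\bmod pD, \quad
 f_2\equiv1\bmod p, \quad F\equiv R\bmod\ell.
\]
These conditions are preserved if we add to $F$ an element of
$\ell pD\,\Lambda(\alpha,ut)$. By Lemma \ref{liouville} (ii), we may
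therefore assume that
\[
 \|F\|\ll DH^{n-2}(ut)^{1/n}.
\]
From (\ref{z2}), we get
\begin{equation}
 \label{zF}
 \scal{\uz}{F}\equiv z_0f_0+uf_1/c_1 \bmod v.
\end{equation}
So $\scal{\uz}{F}$ is divisible by $pu$. It is also divisible by
$\ell$. Thus $k=\scal{\uz}{F}/u$ is an integer divisible by $p\ell$,
and $|k|\le2\|F\|/H$ by (\ref{z1}). The polynomial $Q=F-kP$ satisfies
\[
 \scal{\uz}{Q}=0, \quad Q\equiv F\bmod p\ell, \quad
 Q(\alpha)=f_0 \et \|Q\|\le3\|F\|.
\]
By (\ref{zF}), we also have
\[
 Q'(\alpha)=f_1-kc_1\equiv-c_1z_0f_0/u \bmod Dbt^3,
\]
and so $|Q'(\alpha)|_p=1/(Dt)$. As $|\theta-\alpha|_p=D/u<1/(Dt)$, it
follows that $|Q'(\theta)|_p=1/(Dt)$. On the other hand,
(\ref{pairing}) and (\ref{z3}) give
$z_0Q(\theta)\equiv\scal{\uz}{Q}=0$ modulo $v$, so that
$|Q(\theta)|_p\le1/v<(Dt)^{-2}$. By Hensel's lemma, $Q$ has a root
$\alpha_1\in\bZ_p$ with
\begin{equation}
 \label{root}
 |\alpha_1-\theta|_p\le\frac{Dt}v\le\frac1{ubt} \et
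 |Q'(\alpha_1)|_p=\frac1{Dt}.
\end{equation}
The roots $\alpha_1$ coming from distinct classes of $\zeta$ are thus
incongruent modulo $ut/D$, and a fortiori modulo $u^2$.

Since $Q\equiv F$ modulo $p\ell$, the content of $Q$ is prime to
$p\ell$. Let $P_1$ be its primitive part. Modulo $\ell$, it is a
non-zero multiple of $R$. So it is irreducible of degree $n$ modulo
$\ell$, and it is not a multiple of $P$. We have $D_1=Dt$ and
$|P_1(\alpha)|_p=1/(ut)$. By Lemma \ref{liouville} (i), this implies
\[
 H_1\ge(ut)^{1/n}/H\ge u^{1/n}\ge H^2.
\]
In the other direction, we have
$S_1\ll DH^{n-2}bt^{1/n}(Dt)^{1/(2n^2)}$. Since
$1/n+1/(2n^2)\le5/8$, we obtain
\begin{equation}
 \label{S1}
 H_1\le S_1\le bt^{2/3}\le u.
\end{equation}
Hence $D_1\ge u^\epsilon\ge H_1^\epsilon$, and the pair
$(P_1,\alpha_1)$ is admissible.

\medskip
\noindent{\bf Step 3: the estimates.}
Let $\xi\in\cB_1$. Then $|\xi-\alpha_1|_p\le u^{-2}\le1/(ubt)$. By
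(\ref{thetaeta}) and (\ref{root}), we have $\xi\equiv\theta$ modulo
$ubt$ and $\xi\equiv\eta$ modulo $u$. In particular
$|\xi-\alpha|_p=D/u\le H^{-2n}$, which completes the proof of (a).
As $u>D^2$, the linear term dominates in the expansion of $P(\xi)$ at
$\alpha$. Altogether, recalling that $r\le u$, we get
\begin{equation}
 \label{three}
 |P(\xi)|_p=1/u, \quad \uy\in M(\xi,r) \et \uz\in M(\xi,ubt).
\end{equation}

Put $Z=(u/H)^{1/n}$, so that (\ref{normy}) reads
$\|\uy\|Z\ll\beta^{-2}r$. Let $q$ be a level with $S\le X\le S_1$,
where $X=q^{1/(n+1)}$. We apply (\ref{ranges}) to one of the three
vectors in (\ref{three}). If $X\le Z/\beta$, the polynomial $P$ gives
\[
 \Delta(\xi,q)\le\max\{H/X,\,(X/Z)^n\}\le\beta^{-1}.
\]
If $Z/\beta\le X\le\beta Z$, we use $\uy$. Since $\|\uy\|\ll u/Z$ and
$X^n\ge u/(H\beta^n)$, while $Z\ge H^{(C-1)/n}\ge H\beta^{n+1}$, we
find
\[
 \Delta^*(\xi,q)\le\max\Big\{\frac{\|\uy\|}{X^n},\frac{\|\uy\|X}r\Big\}
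 \ll\max\Big\{\frac{H\beta^n}Z,\frac1\beta\Big\}=\beta^{-1}.
\]
If $X\ge\beta Z$, we use $\uz$. By (\ref{z1}) and (\ref{S1}), we find
\[
 \Delta^*(\xi,q)\le2\max\Big\{\Big(\frac ZX\Big)^n,\frac X{bt}\Big\}
 \le2\max\{\beta^{-n},t^{-1/3}\}\le2\beta^{-1}.
\]
In all cases, the minimum in (b) is
$\ll\beta^{-1}\le H^{-\epsilon/(2n^2)}$. Since
$q\le u^{n+1}\le H^{3C(n+1)}$, we have
$q^{-\nu}\ge H^{-3\epsilon/(7n^2)}$, and (b) follows because $H$ is
large.

For (c), let $q$ be the smallest level with $X\ge Z$. Then $X\ll Z$,
and $q\ge(u/H)^{1+1/n}\ge u$. Let $A$ be a non-zero element of
$\Lambda(\xi,q)$. If $A$ is a multiple of $P$, then (\ref{three})
shows that $\|A\|\ge Hq/u\ge X$. Otherwise, since $A(\alpha)\equiv0$
modulo $u/D$, Lemma \ref{liouville} (i) gives
$\|A\|\ge(u/D)^{1/n}/H\gg X/(HD)$. Therefore
$\Delta(\xi,q)\gg H^{-2n-1}$, and so
\[
 \Delta(\xi,q)\ge H^{-2n-2}\ge q^{-(2n+2)/C}. \qedhere
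\]
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{close}}

Start from the pair given by Lemma \ref{start}, and apply Proposition
\ref{step} repeatedly. This produces a tree of admissible pairs.
Consider an infinite branch $(P_i,\alpha_i)_{i\ge0}$, and let $u_i$ be
the level attached by the proposition to $(P_i,\alpha_i)$. By (a), we
have
\begin{equation}
 \label{growth}
 u_i^{C/n}\le H_{i+1}^C\le u_{i+1}\le H_{i+1}^{3C}\le u_i^{3C}.
\end{equation}
So $(u_i)_{i\ge0}$ is increasing, $H_i$ and $S_i$ tend to infinity,
and the nested balls $\cB_i$ have a single common point $\xi$. Let
$\cK$ be the set of all points obtained in this way.

We first bound the dimension of $\cK$ from below. By (a), the balls of
the successors of $(P_i,\alpha_i)$ have radius at most $u_i^{-2}$.
They thus lie in distinct classes modulo $u_i^2$. Define a probability
measure $m$ on $\cK$ by sharing the mass of each ball equally among
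its successors. Let $U$ be a closed ball of radius $\varrho$, with
$0<\varrho\le u_0^{-2}$, centered at a point $\xi\in\cK$. On the
branch of $\xi$, choose $i$ such that
$u_{i+1}^{-2}<\varrho\le u_i^{-2}$. Then $U\cap\cK\subseteq\cB_{i+1}$
and, using (\ref{growth}), we get
\[
 m(U)\le u_i^{-\epsilon/2}\le u_{i+1}^{-\epsilon/(6C)}
 \le\varrho^{\epsilon/(12C)}.
\]
By the mass distribution principle, $\cK$ has Hausdorff dimension at
least $\epsilon/(12C)$. The same is true of the set of its
transcendental elements, since algebraic numbers are countable.

Let $\xi\in\cK$ be transcendental. The intervals $[S_i,S_{i+1}]$
attached to its branch cover all large real numbers. So, by (b) and
(\ref{transfer}), both $\Delta(\xi,q)$ and $\Delta^*(\xi,q)$ are
$\ll q^{-\nu/n}$ for every large level $q$. By (c) and
(\ref{transfer}), both are $\gg q^{-n(2n+2)/C}$ for infinitely many
levels $q$. Lemma \ref{exponents} then shows that the two differences
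\[
 \frac1{n+1}-\frac1{\hw_n(\xi)+1} \et
 \frac n{n+1}-\frac1{\hl_n(\xi)+1}
\]
belong to the interval $[\nu/n,\ n(2n+2)/C]$. In particular,
\[
 \hw_n(\xi)\ge n+\frac\nu n \et \hl_n(\xi)\ge\frac1n+\frac\nu n.
\]
As $C$ can be chosen in terms of $n$ alone, this proves Theorem
\ref{main} with $\delta=\nu/n\le\epsilon/(12C)$. Theorem \ref{close}
follows by taking $C$ large in terms of $n$ and $\kappa$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\xi$ be as in Theorem \ref{main}. Choose $a$ with
$1/(\hl_n(\xi)+1)<a<n/(n+1)$, and then $\tau$ with $0<\tau<n+1$ and
$a+1/\tau<1$. For large $Y$, let $q$ be the smallest level with
$q\ge Y^\tau$. By Lemma \ref{exponents}, there is a non-zero point
$\ux\in M(\xi,q)$ with $\|\ux\|\le q^a$. Each polynomial $F$ as in the
statement belongs to $\Lambda(\xi,q)$. So $\scal{\ux}{F}$ is an
integer divisible by $q$, of absolute value at most $q^{a+1/\tau}<q$.
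All these polynomials are therefore orthogonal to $\ux$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBS} D.~Badziahin, Y.~Bugeaud and J.~Schleischitz,
On simultaneous rational approximation to a $p$-adic number and its
integral powers, II, arXiv:2007.14785.

\bibitem{BDV} V.~Beresnevich, D.~Dickinson and S.~Velani,
Diophantine approximation on planar curves and the distribution of
rational points, {\it Ann.\ of Math.} {\bf 166} (2007), 367--426.

\bibitem{Bu} Y.~Bugeaud,
On simultaneous uniform approximation to a $p$-adic number and its
square, {\it Proc.\ Amer.\ Math.\ Soc.} {\bf 138} (2010), 3821--3826.

\bibitem{BT} Y.~Bugeaud and O.~Teuli\'e,
Approximation d'un nombre r\'eel par des nombres alg\'ebriques de
degr\'e donn\'e, {\it Acta Arith.} {\bf 93} (2000), 77--86.

\bibitem{Ca} J.~W.~S.~Cassels,
{\it An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{DS} H.~Davenport and W.~M.~Schmidt,
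Approximation to real numbers by algebraic integers,
{\it Acta Arith.} {\bf 15} (1969), 393--416.

\bibitem{Di} A.~B.~Dixit,
On the $p$-adic Wirsing problem, arXiv:2608.17686.

\bibitem{Kh} A.~Khintchine,
\"Uber eine Klasse linearer diophantischer Approximationen,
{\it Rend.\ Circ.\ Mat.\ Palermo} {\bf 50} (1926), 170--195.

\bibitem{KMWW} D.~Kleinbock, N.~Moshchevitin, J.~Warren and B.~Weiss,
Singularity, weighted uniform approximation, intersections and rates,
arXiv:2409.15607.

\bibitem{KMW} D.~Kleinbock, N.~Moshchevitin and B.~Weiss,
Singular vectors on manifolds and fractals, arXiv:1912.13070.

\bibitem{Po} A.~Po\"els,
On uniform polynomial approximation, arXiv:2405.07219.

\bibitem{Ro} D.~Roy,
Approximation to real numbers by cubic algebraic integers I,
{\it Proc.\ London Math.\ Soc.} {\bf 88} (2004), 42--62.

\bibitem{Sc} J.~Schleischitz,
On uniform approximation to successive powers of a real number,
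arXiv:1603.09236.

\bibitem{Sp} V.~G.~Sprind\v{z}uk,
{\it Mahler's problem in metric number theory},
Amer.\ Math.\ Soc., 1969.

\bibitem{Te} O.~Teuli\'e,
Approximation d'un nombre $p$-adique par des nombres alg\'ebriques,
{\it Acta Arith.} {\bf 102} (2002), 137--155.

\bibitem{Ze} D.~Zelo,
{\it Simultaneous approximation to real and $p$-adic numbers},
Ph.D.\ thesis, University of Ottawa, arXiv:0903.0086.

\end{thebibliography}

\end{document}
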